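\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{pro}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\newcommand{\dv}{\operatorname{div}}
\newcommand{\Bu}{\boldsymbol{u}}
\newcommand{\Bv}{\boldsymbol{v}}
\newcommand{\Bw}{\boldsymbol{w}}
\newcommand{\BF}{\boldsymbol{F}}
\newcommand{\Be}{\boldsymbol{e}}
\newcommand{\bU}{\bar{\boldsymbol{U}}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\La}{\Lambda}
\newcommand{\ls}{\lesssim}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

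\title[Stability of Hagen--Poiseuille flows without symmetry]
{Structural stability of Hagen--Poiseuille flows in a pipe without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Hagen--Poiseuille flow in an infinite circular pipe is
structurally stable for every flux $\Phi\ge0$, with no symmetry assumption.
The external force may have $L^2$ norm up to $\varepsilon_0(1+\Phi)^{1/2}$.
Forces of this size can change the velocity by a fixed fraction of the
Hagen--Poiseuille velocity, and in this sense the exponent $1/2$ is optimal.
The resolvent of the linearized operator at zero is shown to have norm of
exact order $Re^2$. For axisymmetric forces we obtain an $H^2$ estimate that
does not depend on the flux. The proofs rest on an identity for the
linearized system whose real part is a sum of squares and does not contain
the flux.
\end{abstract}

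\maketitle

\section{Introduction and Main Results}

Leray's problem asks for a solution of the steady Navier--Stokes system
\begin{equation}\label{NS}
\Bu\cdot\nabla\Bu-\Delta\Bu+\nabla p=\BF,\qquad \dv\Bu=0
\end{equation}
in a nozzle with cylindrical ends, which has a prescribed flux and tends to
Poiseuille flows at infinity. Amick \cite{Amick} solved it for small flux.
Ladyzhenskaya and Solonnikov \cite{LS} constructed solutions for every flux,
but their behavior at infinity is not known when the flux is large; see
\cite{Galdi}. A basic question behind this problem is whether a Poiseuille
flow with large flux is isolated among steady flows and persists under an
external force.

We study this question in the pipe $\Omega=B\times\mathbb R$, where $B$ is the
unit disk. Points are written $(x,z)$ with $x\in B$, and $(r,\theta)$ are polar
coordinates for $x$. We impose
\begin{equation}\label{BC}
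\Bu=0\ \text{ on }\partial\Omega,\qquad \int_B u^z\,dx=\Phi\ge0 .
\end{equation}
The Hagen--Poiseuille flow is
\[
\bU=\lambda V\Be_z,\qquad V=1-r^2,\qquad \lambda=2\Phi/\pi ,
\]
and the system linearized around it is
\begin{equation}\label{LNS}
\bU\cdot\nabla\Bv+\Bv\cdot\nabla\bU-\Delta\Bv+\nabla P=\BF\quad\text{in }\Omega .
\end{equation}
We look for perturbations in
$\cH=\{\Bv\in H^2(\Omega)\cap H^1_0(\Omega):\dv\Bv=0\}$, with
$\nabla P\in L^2(\Omega)$. Every element of $\cH$ has zero flux. We write
$\Bv=(\Bv^\perp,v^z)$, where $\Bv^\perp$ is the component in the cross section.

The known results for large flux in $\Omega$ concern axisymmetric flows. For
axisymmetric $\BF$ with $\|\BF\|_{L^2}\le\varepsilon_0$, Wang and Xie \cite{WX1}
constructed a locally unique axisymmetric solution with
\begin{equation}\label{old}
\|\Bu-\bU\|_{H^{5/3}}\le C\|\BF\|_{L^2},\qquad
\|\Bu-\bU\|_{H^2}\le C(1+\Phi^{1/4})\|\BF\|_{L^2}.
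\end{equation}
In \cite{WX2} they treated axisymmetric forces with
$\|\BF\|_{L^2}\le\Phi^{1/96}$ for large $\Phi$. Sha, Wang and Xie \cite{SWX}
recently showed that, for $\BF=0$, the only bounded axisymmetric solution with
$u^z\ge0$ is $\bU$. For general perturbations, Chen, Wei and Zhang \cite{CWZ}
proved linear stability in a periodic pipe when the Reynolds number is large
compared with $1$ and with the period. This leaves out intermediate fluxes, as
well as axial wavelengths of order $\Phi$ or more, which are always present in
$\Omega$. In a two-dimensional channel, structural stability for every flux,
with constants depending on the flux, is due to Galdi, Gazzola, Korobkov, Ren
and Sperone \cite{GGKRS}.

Our first result solves the linearized problem for all fluxes and all forces.
Throughout, $C$, $c$ and $\varepsilon_j$ are positive absolute constants.

\begin{theorem}\label{thm1}
For every $\Phi\ge0$ and $\BF\in L^2(\Omega)$, the system \eqref{LNS} has a
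unique solution $\Bv=\cT\BF\in\cH$. It satisfies
\begin{equation}\label{main}
\|\Bv^\perp\|_{H^2(\Omega)}+\frac{\|v^z\|_{H^2(\Omega)}}{1+\Phi}
+\frac{\|\Bv\|_{L^\infty(\Omega)}}{(1+\Phi)^{1/2}}\le C\|\BF\|_{L^2(\Omega)} .
\end{equation}
If $\BF$ is axisymmetric, then so is $\Bv$, and
\begin{equation}\label{mainaxi}
\|\Bv\|_{H^2(\Omega)}\le C\|\BF\|_{L^2(\Omega)} .
\end{equation}
\end{theorem}

Although $\cT$ can amplify a force by a factor of order $\Phi$, the nonlinear
problem can be solved for forces that grow with $\Phi$. In the next statement,
$\|\cdot\|_X$ is a norm on $\cH$ defined in Section~\ref{secnon}. For each
$\Phi$ it is equivalent to the $H^2$ norm.

\begin{theorem}\label{thm2}
There are $\varepsilon_0,\varepsilon_1>0$ with the following property. Let
$\Phi\ge0$ and
\begin{equation}\label{small}
\|\BF\|_{L^2(\Omega)}\le\varepsilon_0(1+\Phi)^{1/2}.
\end{equation}
Then \eqref{NS}--\eqref{BC} has exactly one solution $\Bu=\bU+\Bv$ with
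$\Bv\in\cH$ and $\|\Bv\|_X\le\varepsilon_1(1+\Phi)^{1/2}$. The perturbation
$\Bv$ satisfies \eqref{main}. If $\BF$ is axisymmetric, then so is $\Bv$, and
\eqref{mainaxi} holds. Moreover, any solution $\bU+\tilde\Bv$ with
$\tilde\Bv\in\cH$ and
$\|\tilde\Bv\|_{H^{5/4}(\Omega)}\le\varepsilon_0(1+\Phi)^{1/4}$ coincides with
$\Bu$.
\end{theorem}

\begin{remark}
Theorem~\ref{thm2} removes the axisymmetry assumed in \cite{WX1,WX2} and raises
the exponent $1/96$ of \cite{WX2} to $1/2$. In the axisymmetric case it also
removes the factor $\Phi^{1/4}$ from \eqref{old}.
\end{remark}

The powers of $\Phi$ in \eqref{main} and \eqref{small} are sharp in the
following sense.

\begin{theorem}\label{thm3}
For every $\Phi\ge2$ there is a smooth compactly supported force $\BF_\Phi$
with $\|\BF_\Phi\|_{L^2(\Omega)}=1$ such that
\[
\|(\cT\BF_\Phi)^z\|_{L^2(\Omega)}\ge c\,\Phi,\qquad
\|\cT\BF_\Phi\|_{L^\infty(\Omega)}\ge c\,\Phi^{1/2}.
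\]
For $0<\varepsilon\le\varepsilon_0$, the solution given by Theorem~\ref{thm2}
for $\BF=\varepsilon\Phi^{1/2}\BF_\Phi$ satisfies
$\|\Bu-\bU\|_{L^\infty}\ge c\,\varepsilon\|\bU\|_{L^\infty}$.
\end{theorem}

\begin{remark}
Thus, as $\Phi\to\infty$, the relative deviation
$\|\Bu-\bU\|_{L^\infty}/\|\bU\|_{L^\infty}$ tends to zero for all forces of size
$o(\Phi^{1/2})$, and this fails at size $\varepsilon\Phi^{1/2}$. We make no claim
of nonexistence or nonuniqueness for larger forces, nor of optimality within the
axisymmetric class. Global uniqueness and Leray's problem are not settled here.
\end{remark}

\begin{remark}
With $Re=\lambda$, the resolvent at zero of the operator linearized around
$V\Be_z$ with viscosity $1/Re$ is $Re\,\cT$, up to sign. By Theorems~\ref{thm1}
and~\ref{thm3}, its $L^2$ norm lies between $c\,Re^2$ and $C\,Re^2$ for
$\Phi\ge2$. This is the growth computed by Meseguer and Trefethen \cite{MT}.
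\AA s\'en and Kreiss \cite{AK} proved an upper bound of this order for certain
combinations of the wave numbers and $Re$.
\end{remark}

We now describe the method. We use the unknowns $x\cdot\Bv^\perp$ and
$x\cdot\Delta\Bv^\perp$. These, and the equation \eqref{eqZ} for the second one,
come from \cite{CWZ}. The idea of testing a fourth order equation with the
unknown divided by the base flow is due to McLeod \cite[Chapter 10]{HM} in two
dimensions, and was developed in \cite{GGKRS}. In three dimensions the fourth
order equation is coupled to the axial velocity and the pressure. Our main
observation is that two further multipliers cancel the pressure and complete
the coupling terms to a square. The resulting identity controls the shear at
the wall, so no boundary layer has to be constructed. In the nonlinear problem
the axial perturbation can be comparable to $\bU$. We therefore measure it with
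a frequency dependent weight, and we prove the linear estimates in a norm for
the force that is weaker than $L^2$.

Section~\ref{secid} derives the identity. Section~\ref{secscalar} treats a
convection--diffusion equation, and Section~\ref{secunif} gives the uniform
estimates for each frequency. Theorem~\ref{thm1} is proved in
Section~\ref{secex}, and Theorems~\ref{thm2} and~\ref{thm3} in
Section~\ref{secnon}. Elementary inequalities are collected in the appendix.

\section{Fourier formulation and a priori identity}\label{secid}

\subsection{Fourier formulation}
We write $a\ls b$ for $a\le Cb$. The norm and inner product of $L^2(B)$ are
$\|\cdot\|$ and $\ip{\cdot}{\cdot}$, and $|\cdot|_\partial$ is the norm of
$L^2(\partial B)$.

Fix $\zeta=(n,\xi)\in\mathbb Z\times(\mathbb R\setminus\{0\})$. A scalar function
on $B$ is \emph{of type $\zeta$} if it has the form $h(r)e^{in\theta}$. A vector
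field is of type $\zeta$ if its cylindrical components are. The factor
$e^{i\xi z}$ is understood, so that on such functions
\[
\nabla=(\nabla_\perp,i\xi),\qquad \Delta=\Delta_\perp-\xi^2,\qquad
\dv u=\dv_\perp u^\perp+i\xi u^z .
\]
The norms of $H^j(B)$ involve only $\nabla_\perp$. Every $\Bv\in L^2(\Omega)$ is
a superposition $\sum_n\int\hat\Bv(\zeta)e^{i\xi z}d\xi$ with $\hat\Bv(\zeta)$ of
type $\zeta$, and Plancherel's theorem applies to $\Bv$ and its derivatives. Set
\[
k=\lambda\xi,\qquad N=1+|n|,\qquad \kappa=|n|+|\xi|,\qquad K=1+\kappa,\qquad
\La=K+|k|^{1/3}.
\]
For a vector field $h$ of type $\zeta$, the Cartesian combinations $h^1\pm ih^2$
have angular frequencies $n\pm1$. Hence, pointwise,
\begin{equation}\label{pt}
\kappa|h|\le\sqrt2\,|\nabla h|\ \text{ for scalars},\qquad
(\kappa-1)|h|\le\sqrt2\,|\nabla h|\ \text{ for vector fields}.
\end{equation}
We also put
\[
A=-\Delta+ikV,\qquad Q(h)=\|\nabla h\|^2+|k|\,\|V^{1/2}h\|^2,\qquad
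[h]=\La^2\|h\|+\|\Delta h\| .
\]

For $u,p,F$ of type $\zeta$, and with $W=x\cdot u^\perp=ru^r$, the linearized
problem reads
\begin{equation}\label{mode}
\begin{gathered}
Au^\perp+\nabla_\perp p=F^\perp,\qquad Au^z-2\lambda W+i\xi p=F^z,\\
\dv u=0,\qquad u|_{\partial B}=0 .
\end{gathered}
\end{equation}
Assume for now that $u$ and $p$ are smooth on $\overline B$. Define
\[
d=\dv_\perp u^\perp=-i\xi u^z,\qquad Z=x\cdot\Delta u^\perp=\Delta W-2d,\qquad
\phi=\frac WV,\qquad s=d+2\phi .
\]
On $\partial B$ we have $W=d=0$ and $\partial_rW=rd-inu^\theta=0$. So $\phi$ is
smooth on $\overline B$. Since
\begin{equation}\label{DW}
\Delta W=V\Delta\phi-4r\partial_r\phi-4\phi ,
\end{equation}
we obtain
\begin{equation}\label{bdry}
\phi=s=d=0,\qquad \nabla W=0,\qquad Z=\Delta W=-4\partial_r\phi
\qquad\text{on }\partial B .
\end{equation}

Take the divergence of the momentum equation, and multiply its axial component
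by $-i\xi$. This gives, respectively,
\begin{gather}
\Delta p=4ikW+\dv F,\label{eqp}\\
-\Delta d+ikVs+\xi^2p=-i\xi F^z.\label{eqd}
\end{gather}
Next apply $x\cdot\Delta$ to the first equation of \eqref{mode}. We have
$x\cdot\Delta^2u^\perp=\Delta Z-2\Delta d$ and
$x\cdot\Delta(Vu^\perp)=VZ-4r\partial_rW$. By \eqref{eqp}, the terms containing
$r\partial_rW$ cancel, and
\begin{equation}\label{eqZ}
AZ+2\Delta d=R ,
\end{equation}
where
\begin{equation}\label{R}
R=x\cdot(\Delta F^\perp-\nabla_\perp\dv F)
=-in(\partial_1F^2-\partial_2F^1)-\xi^2x\cdot F^\perp-i\xi r\partial_rF^z .
\end{equation}
By \eqref{DW}, $V(Z+2s)=V(\Delta W+4\phi)=\dv(V^2\nabla\phi)$. Adding twice
\eqref{eqd} to \eqref{eqZ} and changing the sign, we find
\begin{equation}\label{eqW}
\Delta^2W-2\Delta d-ik\dv(V^2\nabla\phi)-2\xi^2p=2i\xi F^z-R .
\end{equation}

\subsection{The a priori identity}
Define
\begin{align*}
\cD&=\|V^{1/2}\nabla^2\phi\|^2+2\|\nabla_\perp\phi\|^2+2|\partial_r\phi|_\partial^2
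+\|\nabla s\|^2+\xi^2\|\nabla u^\perp\|^2,\\
\cE&=\|V\nabla\phi\|^2+\|V^{1/2}s\|^2+\xi^2\|V^{1/2}u^\perp\|^2,\\
\cI&=4\Im\ip{\nabla s}{\nabla\phi}-4\Im\ip{r\partial_r\phi}{\Delta\phi},\\
\cF&=\ip{2i\xi F^z-R}{\phi}-i\xi\ip{F^z}{s}+\xi^2\ip{F^\perp}{u^\perp}.
\end{align*}

\begin{pro}\label{identity}
Every smooth solution of \eqref{mode} satisfies
\begin{equation}\label{id}
\cD+i(k\cE+\cI)=\cF .
\end{equation}
Moreover, with $m=|\nabla\phi|+|s|+|\xi u^\perp|$,
\begin{equation}\label{Fbound}
|\cF|\ls\int_B\big(\kappa|F^\perp|+|\xi||F^z|\big)\,m\,dx .
\end{equation}
\end{pro}

\begin{proof}
Pair \eqref{eqW} with $\phi$, \eqref{eqd} with $s$, and the first equation of
\eqref{mode} with $\xi^2u^\perp$, and add. The pressure contributes
$\xi^2\ip{p}{-2\phi+s-d}=0$. By \eqref{bdry}, what remains is
\begin{equation}\label{id1}
\ip{\Delta^2W}{\phi}+\ip{\nabla d}{\nabla(s+2\phi)}+\xi^2\|\nabla u^\perp\|^2
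+ik\cE=\cF .
\end{equation}
Green's formula, \eqref{DW}, \eqref{bdry} and $d=s-2\phi$ give
\begin{align*}
\ip{\Delta^2W}{\phi}&=\|V^{1/2}\Delta\phi\|^2-4\ip{r\partial_r\phi}{\Delta\phi}
+4\|\nabla\phi\|^2+4|\partial_r\phi|_\partial^2,\\
\ip{\nabla d}{\nabla(s+2\phi)}&=\|\nabla s\|^2-4\|\nabla\phi\|^2
+4i\,\Im\ip{\nabla s}{\nabla\phi}.
\end{align*}
Since $\phi=0$ on $\partial B$, Rellich's identity in the disk yields
\[
\Re\ip{r\partial_r\phi}{\Delta\phi}
=\tfrac12|\partial_r\phi|_\partial^2+\xi^2\|\phi\|^2 .
\]
Let $T_{ij}=|\nabla_\perp\phi|^2\delta_{ij}
-\Re(\partial_i\phi\,\partial_j\bar\phi)$ for $i,j=1,2$. Then
$\partial_i\partial_jT_{ij}=|\nabla_\perp^2\phi|^2-|\Delta_\perp\phi|^2$,
$\operatorname{tr}T=|\nabla_\perp\phi|^2$, and $Tx=0$ on $\partial B$.
Integrating against $V$ gives
\[
\|V^{1/2}\Delta_\perp\phi\|^2=\|V^{1/2}\nabla_\perp^2\phi\|^2+2\|\nabla_\perp\phi\|^2 .
\]
Also $-\Re\ip{\Delta_\perp\phi}{V\phi}=\|V^{1/2}\nabla_\perp\phi\|^2+2\|\phi\|^2$.
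Therefore
\[
\|V^{1/2}\Delta\phi\|^2=\|V^{1/2}\nabla^2\phi\|^2+2\|\nabla_\perp\phi\|^2
+4\xi^2\|\phi\|^2 .
\]
When these formulas are inserted in \eqref{id1}, the terms $4\|\nabla\phi\|^2$
and $4\xi^2\|\phi\|^2$ cancel, and \eqref{id} follows. To obtain
\eqref{Fbound}, move the derivatives in \eqref{R} onto $\phi$, using
$\ip{(r\partial_r+2)F^z}{\phi}=-\ip{F^z}{r\partial_r\phi}$.
\end{proof}

In particular, $F=0$ forces $\cD=0$ and hence $u=0$, whatever the flux.

\section{Analysis of the convection--diffusion equation}\label{secscalar}

For scalars or vector fields of type $\zeta$, define
\begin{align*}
\|h\|_{\cX}&=[h]+|k|^{1/2}\|V^{1/2}\nabla h\|+K\La^{-1}|k|\,\|Vh\|,\\
\|G\|_{\cY_1}&=\La^{-1}\|G/V\|+\La^{-3/2}\|V^{-1/2}\nabla G\|+K\La^{-1}\|G\|,\\
\|G\|_{\cY}&=\inf\{\|G_0\|+\|G_1\|_{\cY_1}:G=G_0+G_1\}.
\end{align*}
All splittings are into functions of type $\zeta$. A function with finite
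$\cY_1$ norm belongs to $H^1_0(B)$. With $\rho=V+\La^{-1}$, the definitions give
\begin{equation}\label{Yprop}
K\La^{-1}\|G\|\le\|G\|_{\cY}\le\|G\|,\qquad \|G/\rho\|\le\La\|G\|_{\cY}.
\end{equation}
Every $G$ has a splitting $G=G_0+G_1$ with
\begin{equation}\label{split}
\|G_0\|\ls\|G\|_{\cY},\quad \|G_1/V\|\ls|k|\La^{-2}\|G\|_{\cY},\quad
\|V^{-1/2}\nabla G_1\|\ls|k|^{1/2}\|G\|_{\cY}.
\end{equation}
Indeed, if $|k|\le K^3$, then $\La\le2K$ and we take $G_1=0$. Otherwise
$|k|\ge\La^3/8$, and any nearly optimal splitting works.

The first step of the next proof follows the estimate of the swirl velocity in
\cite[Section 3]{WX1}.

\begin{pro}\label{scalar}
If $h\in H^2(B)\cap H^1_0(B)$ is of type $\zeta$ and $Ah=G$, then
$\|h\|_{\cX}\ls\|G\|_{\cY}$.
\end{pro}

\begin{proof}
Pairing with $h$ gives $Q(h)\le\sqrt2\|G\|\|h\|$. By Lemma~\ref{A1},
$\La^2\|h\|+\La\|\nabla h\|\ls\|G\|$. Expanding $\|Ah\|^2$ and integrating by
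parts,
\[
\|G\|^2\ge\|\Delta h\|^2+k^2\|Vh\|^2-4|k|\,\|h\|\,\|\nabla h\| .
\]
Since $|k|\le\La^3$, we get $|k|\|Vh\|\ls\|G\|$. By \eqref{Yprop}, this bounds
the last term of $\|h\|_{\cX}$.

With the Dirichlet condition, $A$ is invertible by the Lax--Milgram theorem. The
estimate just proved also holds for $A^*=-\Delta-ikV$. By duality,
$|k|\|A^{-1}G_1\|\ls\|G_1/V\|$. Hence \eqref{split} gives
$\La^2\|h\|\ls\|G\|_{\cY}$. Finally, pair the equation with $-\Delta h$ and use
$\|\nabla h\|^2\le\|h\|\|\Delta h\|$. This yields
\begin{multline*}
\|\Delta h\|^2+|k|\|V^{1/2}\nabla h\|^2\\
\ls\|G_0\|\|\Delta h\|+\|V^{-1/2}\nabla G_1\|\|V^{1/2}\nabla h\|
+(\La^2\|h\|)^{3/2}\|\Delta h\|^{1/2}.
\end{multline*}
We conclude by \eqref{split} and Young's inequality.
\end{proof}

\section{Uniform estimates independent of the flux}\label{secunif}

Let $(u,p)$ be a smooth solution of \eqref{mode}, and put
\[
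f=\kappa\|F^\perp\|_{\cY}+|\xi|\,\|F^z\|_{\cY}.
\]
We write $F=F_0+F_1$, where $F^\perp$ and $F^z$ are each split as in
\eqref{split}.

\subsection{Estimate for the radial velocity}

\begin{pro}\label{radial}
We have
\[
\|\nabla Z\|+\La\|Z\|+\La^{1/2}|Z|_\partial+\La\|\nabla^2W\|
+\La^2\big(\|\nabla W\|+K\|W\|\big)\ls f .
\]
\end{pro}

\begin{proof}
Let $S=\cD+|k|\cE$.

\emph{Step 1.} We claim that
\begin{equation}\label{mest}
\La\|m\|^2\ls S,\qquad \|Vm\|^2\ls\cE,\qquad \|\nabla d\|^2\ls\cD .
\end{equation}
The second bound is immediate. Lemma~\ref{A1} gives
$\La^2(\|s\|^2+\|\xi u^\perp\|^2)\ls S$. Next,
$K\|V^{1/2}\nabla\phi\|\ls\cD^{1/2}$. This follows from \eqref{pt} applied to
$\nabla\phi$ if $\kappa\ge2$, and from Poincar\'e's inequality for $\phi$ if
$\kappa<2$. Now \eqref{w1}, applied to the components of $\nabla\phi$, gives
\[
\|\nabla\phi\|^2\ls\|V^{1/2}\nabla\phi\|\,\cD^{1/2}.
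\]
Thus $K\|\nabla\phi\|^2\ls\cD$, which proves the third bound. Since
$\|V^{1/2}\nabla\phi\|^2\le\|\nabla\phi\|\cE^{1/2}$, the same inequality gives
$|k|^{1/3}\|\nabla\phi\|^2\ls(|k|\cE)^{1/3}\cD^{2/3}\le S$. This proves the first
bound.

\emph{Step 2.} For $h\in H^1_0(B)$ we have $|\ip{R}{h}|\ls f\,Q(h)^{1/2}$. For the
part of \eqref{R} coming from $F_0$, integrate by parts. The part coming from
$F_1$ is bounded pointwise by
$C(\kappa|\nabla F_1^\perp|+|\xi||\nabla F_1^z|)$, and we use \eqref{split}.

Let $Z_b=r^\La Z|_{r=1}$. Direct integration and \eqref{bdry} give
\[
Q(Z_b)+\La^2\|Z_b\|^2\ls\La|Z|_\partial^2\ls\La\cD .
\]
Pairing \eqref{eqZ} with $h=Z-Z_b\in H^1_0(B)$, we find
$Q(h)^{1/2}\ls f+\|\nabla d\|+Q(Z_b)^{1/2}$. Since $\Delta W=Z+2d$,
Lemma~\ref{A1} and \eqref{mest} yield
\begin{equation}\label{Zest}
\|\nabla Z\|+\La\|Z\|+\La^{1/2}|Z|_\partial+\|\Delta\phi\|\ls f+(\La\cD)^{1/2}.
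\end{equation}

\emph{Step 3.} By \eqref{Fbound}, \eqref{split}, \eqref{mest} and \eqref{Zest},
\begin{align*}
|\cF|&\ls f\big(\|m\|+|k|\La^{-2}\|Vm\|\big)\ls f\La^{-1/2}S^{1/2},\\
|\cI|&\le4\|\nabla\phi\|\big(\|\nabla s\|+\|\Delta\phi\|\big)
\ls f\La^{-1/2}S^{1/2}+S^{1/2}\cD^{1/2}.
\end{align*}
The real part of \eqref{id} gives $\cD\ls f\La^{-1/2}S^{1/2}$. The imaginary part
and Young's inequality give $S\ls f\La^{-1/2}S^{1/2}+\cD$. Hence
\[
S\ls f^2/\La .
\]
The bounds for $Z$ now follow from \eqref{Zest}. Also
$\|d\|\ls\|m\|\ls f/\La$, so Lemma~\ref{A1} gives
\[
K\|\nabla W\|+\|\nabla^2W\|\ls\|Z+2d\|\ls f/\La .
\]
This proves $\La^2\|\nabla W\|\ls f$ when $|k|\le K^3$. When $|k|>K^3$, we have
$\cE\ls f^2\La^{-4}$. Since $\int_BVd\,dx=2\int_BW\,dx$, we have
$4\int_BV\phi\,dx=\int_BVs\,dx$. So $\|\phi\|\ls\cE^{1/2}$ by \eqref{w2}, and
$\|\nabla W\|\le\|V\nabla\phi\|+2\|\phi\|\ls f\La^{-2}$. In both cases
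$K\|W\|\ls\|\nabla W\|$.
\end{proof}

\subsection{Estimate for the pressure}

\begin{pro}\label{pressure}
We have $\kappa\|\nabla p\|_{\cY}\ls f$.
\end{pro}

\begin{proof}
\emph{Step 1.} Pairing the momentum equation with $\nabla p$ gives
\[
\|\nabla p\|^2=\ip{F}{\nabla p}+\int_{\partial B}Z\bar p\,d\theta-4ik\ip{W}{p}.
\]
By \eqref{pt} and the trace inequality
$|p|_\partial^2\ls\|p\|^2+\|p\|\|\nabla p\|$, we have
$\kappa\|p\|+\kappa K^{-1/2}|p|_\partial\ls\|\nabla p\|$. Hence \eqref{Yprop} and
Proposition~\ref{radial} give
\begin{equation}\label{p1}
\kappa\|\nabla p\|\ls\kappa\|F^\perp\|+|\xi|\|F^z\|+K^{1/2}|Z|_\partial+|k|\|W\|
\ls\La K^{-1}f .
\end{equation}

\emph{Step 2.} We claim that
\begin{equation}\label{p2}
\kappa\|\nabla p/\rho\|\ls\La f .
\end{equation}
On $r<1/2$ this follows from \eqref{p1}. On $r>1/2$ we use
\begin{align*}
r\partial_rp&=x\cdot F^\perp+Z-ikVW,\\
(n^2+\xi^2r^2)p&=r\partial_rZ-ikrV^2\partial_r\phi-inrF^\theta-i\xi r^2F^z .
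\end{align*}
The first formula is the radial part of \eqref{mode}. The second follows by
inserting it in \eqref{eqp}. Divide both by $\rho$, and recall that
$\rho\ge V$ and $\rho\ge\La^{-1}$. Hardy's inequality gives
$\|V\nabla\phi\|\ls\|\nabla W\|$. By \eqref{Yprop} and Proposition~\ref{radial},
\begin{align*}
\|\partial_rp/\rho\|_{L^2(r>1/2)}&\ls\La\|F^\perp\|_{\cY}+\La\|Z\|+|k|\|W\|
\ls\La f/\kappa,\\
\kappa^2\|p/\rho\|_{L^2(r>1/2)}&\ls\La\|\nabla Z\|+|k|\|\nabla W\|+\La f\ls\La f .
\end{align*}
This proves \eqref{p2}.

\emph{Step 3.} Let $p_0\in H^1_0(B)$ solve $\Delta p_0=\dv F_0$. Then
$\|\nabla p_0\|^2=\ip{F_0}{\nabla p_0}$, so $\kappa\|\nabla p_0\|\ls f$ by
\eqref{pt}. Thus $q=p-p_0$ also satisfies \eqref{p1} and \eqref{p2}. It solves
$\Delta q=4ikW+\dv F_1$. We have
\[
\|V^{-1/2}W\|^2\le\|W\|\|W/V\|\ls K^{-1}\La^{-4}f^2,\qquad
\kappa|\dv F_1|\ls\kappa|\nabla F_1^\perp|+|\xi||\nabla F_1^z| .
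\]
Therefore $\kappa\|V^{-1/2}\Delta q\|\ls\La^{3/2}f$.

Fix a smooth function $0\le\sigma_0\le1$ that equals $0$ on $[0,1/4]$ and $1$ on
$[1/2,\infty)$. Put $\sigma=\sigma_0(\La V)$ and
$\eta=V^{-1/2}\sigma\in C_c^\infty(B)$. Then
\[
1-\sigma\ls(\La\rho)^{-1},\qquad \sigma/V\ls\rho^{-1},\qquad
|\partial_r\eta|+V^{-1/2}|\partial_r\sigma|\ls\La^{1/2}\rho^{-1}.
\]
Two integrations by parts give
\[
\|\eta\nabla^2q\|\ls\|\eta\Delta q\|+\|(\partial_r\eta)\nabla q\|
\ls\La^{3/2}f/\kappa .
\]
Together with \eqref{p1} and \eqref{p2} for $q$, this shows that
$\|(1-\sigma)\nabla q\|+\|\sigma\nabla q\|_{\cY_1}\ls f/\kappa$. Since
$\nabla p=\nabla p_0+(1-\sigma)\nabla q+\sigma\nabla q$, the proof is complete.
\end{proof}

\subsection{Estimate for the velocity field}

\begin{pro}\label{velocity}
Every solution $(u,p)\in H^2(B)\times H^1(B)$ of \eqref{mode} of type $\zeta$
satisfies \eqref{p1} and
\begin{align}
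\|u^\perp\|_{\cX}&\ls\|F^\perp\|_{\cY}+|\xi|K^{-1}\|F^z\|_{\cY},\label{uperp}\\
\|u^z\|_{\cX}&\ls\|F^z\|_{\cY}+(1+\lambda|n|\La^{-3})\|F^\perp\|_{\cY}.\label{uz}
\end{align}
\end{pro}

\begin{proof}
We may assume that $(u,p)$ is smooth. Indeed, approximate $-\Delta u+\nabla p$ in
$L^2$ by smooth fields of type $\zeta$, and solve the Stokes system in the pipe
of period $2\pi/|\xi|$. The solutions are smooth, are of type $\zeta$, and
converge to $(u,p)$ in $H^2\times H^1$.

Since $W$ and $\nabla W$ vanish on $\partial B$, Hardy's inequality and
Proposition~\ref{radial} give
\[
\|W\|_{\cY_1}\ls\La^{-1}\|\nabla W\|
+\La^{-3/2}\|\nabla W\|^{1/2}\|\nabla^2W\|^{1/2}\ls\La^{-3}f .
\]
Apply Propositions~\ref{scalar} and~\ref{pressure} to the two momentum equations
in \eqref{mode}. We obtain
\[
\|u^\perp\|_{\cX}\ls f/\kappa,\qquad
\|u^z\|_{\cX}\ls\|F^z\|_{\cY}+f/\kappa+\lambda\La^{-3}f .
\]
As $\lambda|\xi|\le\La^3$, this proves \eqref{uz}. It also proves \eqref{uperp}
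when $\kappa\ge1$.

If $\kappa<1$, then $n=0$ and $K<2$. The swirl solves
$A(u^\theta\Be_\theta)=F^\theta\Be_\theta$. Reflection in a diameter of $B$ shows
that $\|F^\theta\Be_\theta\|_{\cY}\le\|F^\perp\|_{\cY}$, so
Proposition~\ref{scalar} bounds the swirl. The radial part is
$u^r\Be_r=\nabla_\perp\chi$, where $\Delta_\perp\chi=-i\xi u^z$ and
$\chi|_{\partial B}=0$. By elliptic regularity,
\[
\|u^r\Be_r\|_{\cX}\ls\La^2\|\chi\|_{H^2(B)}+\|\chi\|_{H^3(B)}\ls|\xi|\,[u^z].
\]
Now \eqref{uperp} follows from \eqref{uz}.
\end{proof}

\section{Existence of solutions for the linearized problem}\label{secex}

Define the weight
\[
\omega=1+\lambda N\La^{-3}.
\]
Since $\lambda|\xi|\le\La^3$,
\begin{equation}\label{om}
\omega\le1+\lambda,\qquad |\xi|\,\omega\le K,\qquad \lambda K\La^{-3}\le\omega .
\end{equation}
For $\lambda>0$ and $\alpha>3$, the substitution $k=\lambda\xi$ gives
\begin{equation}\label{int}
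\int_{\mathbb R}\La^{-\alpha}d\xi\le C_\alpha\lambda^{-1}N^{3-\alpha}.
\end{equation}

\begin{lemma}\label{embed}
For $\Bv\in\cH$, the left side of \eqref{main} is at most
\[
C\Big(\sum_n\int\big([\hat\Bv^\perp]^2+\omega^{-2}[\hat v^z]^2\big)d\xi\Big)^{1/2}.
\]
\end{lemma}

\begin{proof}
The $H^2$ bounds follow from Lemma~\ref{A1}, \eqref{om} and Plancherel's theorem.
For the $L^\infty$ bound, the frequencies with $\omega\le2$ are handled by
$H^2(\Omega)\subset L^\infty(\Omega)$. If $\omega>2$, then
$\omega\le2\lambda N\La^{-3}$, and Lemma~\ref{A3} gives
$\|\hat\Bv\|_{L^\infty}\ls\lambda N^{1/2}\La^{-4}\,\omega^{-1}[\hat\Bv]$. By
\eqref{int}, $\sum_n\int\lambda^2N\La^{-8}d\xi\ls\lambda$. Now apply the
Cauchy--Schwarz inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}]
Let $\Bv\in\cH$ solve \eqref{LNS}. For almost every $\zeta$, $\hat\Bv(\zeta)$
solves \eqref{mode} with $p=\widehat{\partial_zP}/(i\xi)\in H^1(B)$. So
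Proposition~\ref{velocity}, \eqref{Yprop} and Lemma~\ref{embed} give
\eqref{main}, and hence uniqueness. If $\BF$ is axisymmetric, then
$\hat\Bv(\zeta)=0$ for $n\ne0$, and \eqref{uperp}--\eqref{uz} give
$[\hat\Bv]\ls\|\hat\BF\|$ for $n=0$. This proves \eqref{mainaxi}.

Let $\mathbb P$ be the Helmholtz projection in $L^2(\Omega)$, and define
$L_\lambda:\cH\to\mathbb PL^2(\Omega)$ by
\[
L_\lambda\Bv=\mathbb P\big(-\Delta\Bv+\lambda V\partial_z\Bv
-2\lambda(x\cdot\Bv^\perp)\Be_z\big).
\]
The Stokes operator $L_0$ is onto, by the Lax--Milgram theorem and $H^2$
regularity for the Stokes system in a cylinder \cite[Chapter VI]{Galdi}. We have
shown that $\|\Bv\|_{H^2}\ls(1+\lambda)\|L_\lambda\Bv\|_{L^2}$ for all
$\lambda\ge0$. By the method of continuity \cite[Theorem 5.2]{GT}, every
$L_\lambda$ is onto.
\end{proof}

\section{Nonlinear structural stability}\label{secnon}

If $\lambda<1$, we let $\|\cdot\|_X$ be the $H^2(\Omega)$ norm. In the next two
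subsections $\lambda\ge1$.

\subsection{Function spaces}
For functions of type $\zeta$, put
\begin{align*}
\|g\|_*&=\inf\{\|g_0\|+\lambda^{-1}\La^{-3}\|g_1\|_{H^1(B)}:g=g_0+g_1\},\\
|u|_X&=\|u^\perp\|_{\cX}+\omega^{-1}\|u^z\|_{\cX}+\|\Delta_\perp u^z\|_*,\\
|F|_Y&=\|F^\perp\|_{\cY}+\omega^{-1}\|F^z\|_{\cY}+\|F^z\|_* .
\end{align*}
The last terms serve only to avoid a logarithmic loss near the axis. On $\Omega$
we set
\[
\|\Bv\|_X^2=\sum_n\int|\hat\Bv|_X^2\,d\xi,\qquad
\|\BF\|_Y^2=\sum_n\int|\hat\BF|_Y^2\,d\xi .
\]

\begin{lemma}\label{TXY}
For $\BF\in L^2(\Omega)$ we have $\|\cT\BF\|_X\ls\|\BF\|_Y\ls\|\BF\|_{L^2(\Omega)}$.
\end{lemma}

\begin{proof}
The second inequality is clear. Let $(u,p)$ solve \eqref{mode} with $|F|_Y\le1$.
Proposition~\ref{velocity} and \eqref{om} bound the first two terms of $|u|_X$.
By \eqref{p1}, $K\|\nabla p\|\ls\La\omega$. Therefore
\[
\Delta_\perp u^z+F^z=(\xi^2+ikV)u^z-2\lambda W+i\xi p
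\]
has $H^1(B)$ norm at most $C(\La^2\omega+\lambda+\La\omega)\ls\lambda\La^2$. Hence
$\|\Delta_\perp u^z\|_*\ls1$.
\end{proof}

By Lemmas~\ref{embed} and~\ref{TXY}, $\|\cdot\|_X$ is equivalent to the $H^2$ norm
on $\cH$ for each $\lambda$.

\begin{lemma}\label{decomp}
Let $v\in H^2(B)\cap H^1_0(B)$ be of type $\zeta$ with $|v|_X\le1$. Then
$v^z=a+\lambda b$, where $a,b\in H^2(B)\cap H^1_0(B)$ are of type $\zeta$ and
\[
[a]\ls1,\quad [b]\ls N\La^{-3},\quad \|\nabla_\perp b\|_{L^\infty}\ls\La^{-5/2},\quad
\|\nabla_\perp^2b\|_{L^{24/11}}\ls N\La^{-5/2}.
\]
\end{lemma}

\begin{proof}
If $\omega\le2$, take $b=0$. Otherwise write $\Delta_\perp v^z=g_0+g_1$ with
$\|g_0\|\le2$ and $\|g_1\|_{H^1(B)}\le2\lambda\La^3$. Let $a\in H^1_0(B)$ solve
$(\Delta_\perp-\La^2)a=g_0$, so that $[a]\ls1$. Then $b=(v^z-a)/\lambda$ satisfies
$[b]\ls\omega/\lambda\ls N\La^{-3}$. Since $\lambda\Delta_\perp b=g_1-\La^2a$, we
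also have $\|b\|_{H^3(B)}\ls\La^3$. By interpolation,
\[
\|b\|_{H^{2+1/12}(B)}\ls(N\La^{-3})^{11/12}\La^{1/4}\le N\La^{-5/2}.
\]
Sobolev embedding gives the $L^{24/11}$ bound, and the $L^\infty$ bound when
$|n|\le1$. When $|n|\ge2$, Lemma~\ref{A3} gives
$\|\nabla_\perp b\|_{L^\infty}\ls N^{1/2}\La^{-3}\le\La^{-5/2}$.
\end{proof}

\subsection{Estimate for the convection term}
Let $\zeta_0=\zeta_1+\zeta_2$. A subscript $j$ on $k$, $N$, $K$, $\La$ or $\omega$
refers to $\zeta_j$. Each of the triples $(N_j)$, $(K_j)$, $(\La_j)$ satisfies the
triangle inequalities. By the definition of $\omega$ and \eqref{om},
\begin{equation}\label{ratio}
\omega_j/\omega_0\ls1+\min\{N_j/N_0,\,K_j/K_0\}\qquad\text{if }\La_0\le5\La_j .
\end{equation}
Put $\beta_j=N_j^{1/4}\La_j^{-7/4}$ and
\[
M=\big(N_0^{-3/4}+N_1^{-3/4}+N_2^{-3/4}\big)(\beta_0+\beta_1+\beta_2).
\]
Since $1\le N_j\le\La_j$, each of the following is at most $M$, for all $i,j$:
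\begin{equation}\label{list}
\La_j^{-5/2},\qquad N_1^{-1/2}\La_1^{-1}\La_2^{-1},\qquad
N_i^{-1}N_j^{\gamma}\La_j^{-3/2-\gamma}\quad(\gamma\ge1/4).
\end{equation}

\begin{lemma}\label{modebil}
Let $u,v\in H^2(B)\cap H^1_0(B)$ be divergence free, of types $\zeta_1$ and
$\zeta_2$, with $|u|_X\le1$ and $|v|_X\le1$. Then $u\cdot\nabla v$ is of type
$\zeta_0$, and $|u\cdot\nabla v|_Y\ls M$.
\end{lemma}

\begin{proof}
We use Lemma~\ref{A3} and \eqref{list} throughout. Multiplication maps
$H^2(B)\times H^1(B)$ into $H^1(B)$. So
$u\cdot\nabla v^z=u^\perp\cdot\nabla_\perp v^z-u^z\dv_\perp v^\perp$ has $H^1(B)$
norm at most $C(\omega_1+\omega_2)\ls\lambda$. Hence
$\|u\cdot\nabla v^z\|_*\ls\La_0^{-3}\le M$. It remains to bound the two $\cY$ terms.

Let $h\in H^2(B)\cap H^1_0(B)$ be of type $\zeta_2$ with $[h]\ls1$. Estimating $u$
in $L^\infty$ gives
\begin{align}
\|u^\perp\cdot\nabla_\perp h\|&\ls N_1^{-1/2}\La_1^{-1}\La_2^{-1},\label{b1}\\
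\|\xi_2u^zh\|&\ls N_1^{-1/2}\La_1^{-1}\La_2^{-1}
\qquad\text{if }\La_2\le4\La_1\text{ or }\omega_1\le2 .\label{b2}
\end{align}
For \eqref{b2} we used $\omega_1|\xi_2|\ls\La_2$. This is clear if $\omega_1\le2$.
If $\La_2\le4\La_1$, it follows from $\omega_1|\xi_2|\le\La_2+\La_1^{-2}\La_2^3$.

\smallskip
\emph{Case 1: $\La_1\le4\La_2$.} Let $h=v^\perp$ or $h=v^z/\omega_2$, so that
$\|h\|_{\cX}\le1$. It suffices to prove
$(1+\omega_2/\omega_0)\|u\cdot\nabla h\|_{\cY}\ls M$. By \eqref{ratio} and
$N_2\le N_0+N_1$, the terms covered by \eqref{b1} and \eqref{b2} contribute at most
\[
C(1+N_1/N_0)N_1^{-1/2}\La_1^{-2}\ls M .
\]
There remains $G=\xi_2u^zh$ when $\La_2>4\La_1$ and $\omega_1>2$. Then $\La_0$ is
comparable to $\La_2$, and $[u^z]\le2\lambda N_1\La_1^{-3}$. Put
$\mu=N_1\La_1^{-7/2}$. By \eqref{prod} and $\|u^z/V\|_{L^\infty}\ls\lambda\mu$,
\begin{align*}
\|G/V\|&\ls\mu|k_2|\La_2^{-2}\le\mu\La_2,\\
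\|V^{-1/2}\nabla G\|&\ls\mu|k_2|\big(\La_2^{-3/2}+\|V^{1/2}\nabla h\|\big)
\ls\mu\La_2^{3/2},\\
\|G\|&\ls\mu|k_2|\,\|Vh\|\le\mu\La_2/K_2 .
\end{align*}
Thus $\|G\|_{\cY_1}\ls\mu(1+K_0/K_2)$. By \eqref{ratio}, the contribution of $G$
is at most
\[
C\mu\Big(1+\frac{K_0}{K_2}\Big)\Big(1+\frac{K_2}{K_0}\Big)
\ls\mu\Big(1+\frac{\La_1}{N_2}+\frac{\La_1}{N_0}\Big)\ls M .
\]

\smallskip
\emph{Case 2: $\La_1>4\La_2$.} Now $\La_0$ is comparable to $\La_1$. Write
$v^z=a+\lambda b$ as in Lemma~\ref{decomp}. The terms $u\cdot\nabla v^\perp$ and
$u\cdot\nabla a$ are covered by \eqref{b1} and \eqref{b2}. By \eqref{ratio} and
$N_1\le N_0+N_2$,
\[
\omega_0^{-1}\|\lambda\xi_2u^zb\|
\le\frac{\omega_1}{\omega_0}\La_1^{-2}|k_2|\,\|b\|_{L^\infty}
\ls\Big(1+\frac{N_2}{N_0}\Big)N_2^{1/2}\La_2^{-3}\ls M .
\]
Let $G=u^\perp\cdot\nabla_\perp b$. Since $\lambda/\omega_0\le\La_0^3/K_0$, it
remains to prove
\begin{equation}\label{goal}
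\La_1^3K_0^{-1}\|G\|_{\cY}\ls M .
\end{equation}
By Lemma~\ref{decomp},
\begin{equation}\label{GL2}
\La_1^2\|G\|\ls\La_2^{-5/2}.
\end{equation}
If $K_1\ge\La_1/2$, then $K_0\ge\La_1/4$, and \eqref{goal} follows.

Assume that $K_1<\La_1/2$. Then $|k_1|\ge\La_1^3/8$, so
$\|V^{1/2}\nabla u^\perp\|\ls\La_1^{-3/2}$. Put $\mu=N_2\La_2^{-7/2}$. We claim that
\begin{equation}\label{claim}
\La_1^2\|G/V\|+\La_1^{3/2}\|V^{-1/2}\nabla G\|\ls(K_1+\La_2)\mu .
\end{equation}

On $r<1/2$, the first term is bounded by \eqref{GL2}. There $u^\perp$ has $H^1$
norm, and hence $L^{24}$ norm, at most $C\La_1^{-3/2}$. With all norms taken on
$r<1/2$,
\begin{align*}
\|\nabla G\|&\ls\|\nabla u^\perp\|\|\nabla_\perp b\|_{L^\infty}
+\|u^\perp\|_{L^{24}}\|\nabla_\perp^2b\|_{L^{24/11}}
+|\xi_2|\|u^\perp\|_{L^4}\|\nabla b\|_{L^4}\\
&\ls\La_1^{-3/2}\La_2\,\mu .
\end{align*}

On $r>1/2$, write $G=u^r\partial_rb+in_2r^{-1}\Be_\theta\cdot(bu^\perp)$. By
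\eqref{prod}, the second summand contributes at most $CN_2\mu$ to \eqref{claim}.
For the first summand, $\dv u=0$ and $|\xi_1|\omega_1\le K_1$ give
\[
|\nabla u^r|\ls K_1\big(|u^\perp|+|u^z|/\omega_1\big)\qquad\text{on }r>1/2 .
\]
Since $u^r$ vanishes at $r=1$, it follows that, with all norms taken on $r>1/2$,
\[
\|u^r/V\|+\|V^{-1/2}u^r\|_{L^\infty}\ls\|\partial_ru^r\|\ls K_1\La_1^{-2},\qquad
\|V^{-1/2}\nabla u^r\|\ls K_1\La_1^{-3/2}.
\]
In the same region $\|\partial_rb\|_{L^\infty}\ls\mu$ and
$\|\nabla\partial_rb\|\ls\La_2^{1/2}\mu$. So the first summand contributes at most
$CK_1\mu(1+\La_1^{-1/2}\La_2^{1/2})\ls K_1\mu$. This proves \eqref{claim}.

Finally, \eqref{GL2}, \eqref{claim} and $K_1\le K_0+\La_2$ give
\[
\La_1^3K_0^{-1}\|G\|_{\cY_1}\ls\mu+N_0^{-1}\La_2\,\mu+\La_2^{-5/2}\ls M ,
\]
which implies \eqref{goal}.
\end{proof}

Let $\|\Bv\|_{X_0}^2=\sum_n\int[\hat\Bv]^2d\xi$. This norm dominates the $H^2$ norm
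uniformly in $\lambda$.

\begin{pro}\label{bil}
For $\lambda\ge1$ and $\Bw,\Bv\in\cH$,
\[
\|\Bw\cdot\nabla\Bv\|_Y\ls\lambda^{-1/2}\|\Bw\|_X\|\Bv\|_X,\qquad
\|\Bw\cdot\nabla\Bv\|_{L^2(\Omega)}\ls\lambda^{-1/2}\|\Bw\|_{X_0}\|\Bv\|_{X_0}.
\]
\end{pro}

\begin{proof}
The transform of the product is the convolution in $\zeta$ of the transforms.
Lemma~\ref{modebil} bounds each term of this convolution in $|\cdot|_Y$. For the
second inequality, Lemma~\ref{A3} and \eqref{list} give
$\|u\cdot\nabla v\|\ls M[u][v]$. By Minkowski's inequality and duality, it
therefore suffices to show that
\[
\sum_{n_1,n_2}\iint N_i^{-3/4}\beta_j\,
\Psi_0(\zeta_1+\zeta_2)\Psi_1(\zeta_1)\Psi_2(\zeta_2)\,d\xi_1d\xi_2
\ls\lambda^{-1/2}
\]
for all $i,j$ and all $\Psi_l\ge0$ of norm one in $L^2(\mathbb Z\times\mathbb R)$.
Let $\psi_l(n)=\|\Psi_l(n,\cdot)\|_{L^2(\mathbb R)}$. By \eqref{int} with
$\alpha=7/2$,
\[
\|\beta_j\Psi_j(n_j,\cdot)\|_{L^1(\mathbb R)}\ls\lambda^{-1/2}\psi_j(n_j).
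\]
By Young's inequality on $\mathbb R$, the double integral is at most
$C\lambda^{-1/2}N_i^{-3/4}\psi_0(n_0)\psi_1(n_1)\psi_2(n_2)$. Since
$\|N^{-3/4}\psi_i\|_{\ell^1}\ls1$, Young's inequality on $\mathbb Z$ finishes the
proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm2}}
For $\Bv\in\cH$, the field $\bU+\Bv$ solves \eqref{NS}--\eqref{BC} if and only if
\begin{equation}\label{fix}
\Bv=\cT\BF-\cT(\Bv\cdot\nabla\Bv).
\end{equation}
There is an absolute constant $C_1$ such that
\begin{equation}\label{two}
\|\cT\BF\|_X\le C_1\|\BF\|_{L^2},\qquad
\|\cT(\Bw\cdot\nabla\Bv)\|_X\le C_1(1+\Phi)^{-1/2}\|\Bw\|_X\|\Bv\|_X .
\end{equation}
For $\lambda\ge1$ this follows from Lemma~\ref{TXY} and Proposition~\ref{bil}. For
$\lambda<1$ it follows from Theorem~\ref{thm1} and Sobolev embedding.

Let $\varepsilon_1=1/(4C_1)$ and $\varepsilon_0\le\varepsilon_1/(2C_1)$. The right
side of \eqref{fix} maps the ball $\|\Bv\|_X\le\varepsilon_1(1+\Phi)^{1/2}$ into
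itself, with Lipschitz constant $1/2$. So it has exactly one fixed point $\Bv$
there, and $\|\Bv\|_X\le2C_1\|\BF\|_{L^2}$. This gives \eqref{main}, by
Lemma~\ref{embed} if $\lambda\ge1$ and by Sobolev embedding if $\lambda<1$.

Suppose that $\BF$ is axisymmetric. Then so are the iterates of \eqref{fix}
starting from $0$, and their limit $\Bv$. For $\lambda<1$, \eqref{mainaxi} is
already proved. For $\lambda\ge1$, Proposition~\ref{velocity} shows that
$\cT:L^2\to X_0$ is bounded on axisymmetric fields, uniformly in $\lambda$. By
Proposition~\ref{bil}, \eqref{two} then holds for such fields with $X_0$ in place
of $X$ and another absolute constant. After decreasing $\varepsilon_0$, the same
iterates converge in $X_0$, and $\|\Bv\|_{X_0}\ls\|\BF\|_{L^2}$. This proves
\eqref{mainaxi}.

Finally, let $\tilde\Bv$ be as in the theorem. Then
\[
\|\tilde\Bv\cdot\nabla\tilde\Bv\|_{L^2}
\le\|\tilde\Bv\|_{L^{12}}\|\nabla\tilde\Bv\|_{L^{12/5}}
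\ls\|\tilde\Bv\|_{H^{5/4}}^2 .
\]
By \eqref{fix}, $\|\tilde\Bv\|_X\le C_1(\varepsilon_0+C\varepsilon_0^2)(1+\Phi)^{1/2}$.
For small $\varepsilon_0$ this puts $\tilde\Bv$ in the ball above, so
$\tilde\Bv=\Bv$. \qed

\subsection{Proof of Theorem \ref{thm3}}
The example uses the classical lift-up effect, in which long rolls of size $1$
produce streaks of size $\lambda$. Fix a real function
$0\ne\varphi\in C_c^\infty((0,1)\times\mathbb R)$. For $(x,t)\in B\times\mathbb R$
put
\begin{gather*}
w=\varphi(r,t)\cos\theta,\qquad W=\tfrac12(V\partial_tw-\Delta_\perp w),\\
g=r^{-1}W\Be_r+\partial_\theta(\partial_rW+r\partial_tw)\Be_\theta .
\end{gather*}
These functions are smooth and compactly supported, and do not depend on
$\lambda$. Both $w$ and $W$ are multiples of $\cos\theta$, so
$\dv_\perp g=-\partial_tw$. Hence
\[
\Bv_*(x,z)=\big(g(x,z/\lambda),\ \lambda w(x,z/\lambda)\big)
\]
belongs to $\cH$. It solves \eqref{LNS} with $P=0$ and
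\[
\BF_*=\big(V\partial_tg-\Delta_\perp g-\lambda^{-2}\partial_t^2g,\
-\lambda^{-1}\partial_t^2w\big)(x,z/\lambda).
\]
Since $\lambda\ge1$, we have $\|\BF_*\|_{L^2}\le C\lambda^{1/2}$, while
$\|v_*^z\|_{L^2}\ge c\lambda^{3/2}$ and $\|\Bv_*\|_{L^\infty}\ge c\lambda$. So
$\BF_\Phi=\BF_*/\|\BF_*\|_{L^2}$ satisfies the two linear lower bounds.

Let $\BF=\varepsilon\Phi^{1/2}\BF_\Phi$, and let $\Bv$ be the perturbation from
Theorem~\ref{thm2}. By Lemma~\ref{embed}, \eqref{fix} and \eqref{two},
\[
\|\Bv-\cT\BF\|_{L^\infty}\ls\Phi^{1/2}\|\cT(\Bv\cdot\nabla\Bv)\|_X
\ls\|\Bv\|_X^2\ls\varepsilon^2\Phi .
\]
Therefore $\|\Bv\|_{L^\infty}\ge(c\varepsilon-C\varepsilon^2)\Phi$. Since
$\|\bU\|_{L^\infty}=2\Phi/\pi$, the claim follows after decreasing
$\varepsilon_0$ once more. \qed

\appendix
\section{Some elementary lemmas}

We use Hardy's inequality in the form
\begin{equation}\label{hardy}
\|h/V\|_{H^j(B)}\ls\|h\|_{H^{j+1}(B)},\qquad
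h\in H^{j+1}(B)\cap H^1_0(B),\quad j=0,1,2 .
\end{equation}
Near $\partial B$ it follows from
$h(r,\theta)/(1-r)=-\int_0^1\partial_rh(1-t(1-r),\theta)\,dt$ and Minkowski's
inequality.

\begin{lemma}\label{A1}
Let $h\in H^1_0(B)$ be of type $\zeta$. Whenever the right sides are finite,
\begin{gather*}
K\|h\|\ls\|\nabla h\|,\qquad \La^2\|h\|^2\ls Q(h),\\
K\|\nabla h\|+\|\nabla^2h\|\ls\|\Delta h\|,\qquad
\|\Delta(h/V)\|\ls\|\Delta h\|_{H^1(B)} .
\end{gather*}
\end{lemma}

\begin{proof}
The first bound follows from \eqref{pt} and Poincar\'e's inequality. H\"older's
inequality gives $\|h\|^2\le\|V^{1/2}h\|^{4/3}\|h/V\|^{2/3}$. So
$|k|^{2/3}\|h\|^2\ls Q(h)$ by \eqref{hardy}, which gives the second bound. The
third follows from $\|\nabla h\|^2\le\|h\|\|\Delta h\|$, elliptic regularity and
\[
\|\Delta h\|^2=\|\Delta_\perp h\|^2+2\xi^2\|\nabla_\perp h\|^2+\xi^4\|h\|^2 .
\]
For the last bound, \eqref{hardy} and elliptic regularity give
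\[
\|\Delta(h/V)\|\ls\|h\|_{H^3(B)}+\xi^2\|h\|_{H^1(B)}
\ls\|\Delta h\|+\|\nabla_\perp\Delta h\|+\xi^2\|\nabla h\| ,
\]
and $\xi^2\|\nabla h\|\ls|\xi|\|\Delta h\|$ by the third bound. In this one
inequality, $\|\Delta h\|_{H^1(B)}$ therefore stands for
$\|\Delta h\|+\|\nabla\Delta h\|$ with the full gradient
$\nabla=(\nabla_\perp,i\xi)$. This is the form used in \eqref{Zest}.
\end{proof}

\begin{lemma}\label{A2}
For $g\in H^1(B)$,
\begin{gather}
\|g\|^2\le2\|V^{1/2}g\|^2+\int_BV|g||\nabla_\perp g|\,dx,\label{w1}\\
\|g\|\ls\|V\nabla_\perp g\|+\Big|\int_BVg\,dx\Big| .\label{w2}
\end{gather}
\end{lemma}

\begin{proof}
For \eqref{w1}, integrate
$\dv_\perp(xV|g|^2)=(4V-2)|g|^2+2V\Re(\bar g\,r\partial_rg)$ over $B$. It implies
$\|g\|\le2\|Vg\|+\|V\nabla_\perp g\|$. With $B'=\{V>1/4\}$, this gives
$\|g\|\ls\|g\|_{L^2(B')}+\|V\nabla_\perp g\|$. Apply this to $g-g_{B'}$, where
$g_{B'}$ is the mean of $g$ on $B'$. By Poincar\'e's inequality on $B'$,
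$\|g-g_{B'}\|\ls\|V\nabla_\perp g\|$. Finally,
$|g_{B'}|\ls|\int_BVg\,dx|+\|g-g_{B'}\|$.
\end{proof}

\begin{lemma}\label{A3}
Let $h\in H^2(B)\cap H^1_0(B)$ be of type $\zeta$ with $[h]\le1$. Then
$\|\nabla^jh\|\ls\La^{j-2}$ for $j=0,1,2$, and
\begin{gather*}
\|h\|_{L^\infty}\ls N^{-1/2}\La^{-1},\qquad
\|V^{-1/2}h\|+\|h\|_{L^4}\ls\La^{-3/2},\\
\|h/V\|_{L^\infty}+\|\nabla h\|_{L^\infty(r>1/2)}+\|\nabla h\|_{L^4}\ls\La^{-1/2}.
\end{gather*}
If $h$ is scalar and $|n|\ge2$, then $\|\nabla_\perp h\|_{L^\infty}\ls N^{-1/2}$.
If $g\in H^2(B)\cap H^1_0(B)$ is a scalar of type $\zeta'$ with $[g]\le1$, and
$\La'=\La(\zeta')$, then
\begin{equation}\label{prod}
\begin{aligned}
\|gh/V\|&\ls(\La')^{-1/2}\La^{-2},\\
\|V^{-1/2}\nabla(gh)\|&\ls(\La')^{-1/2}\big(\La^{-3/2}+\|V^{1/2}\nabla h\|\big).
\end{aligned}
\end{equation}
\end{lemma}

\begin{proof}
The $L^2$ bounds follow from $\|\nabla h\|^2\le\|h\|\|\Delta h\|$,
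Lemma~\ref{A1}, and $\|V^{-1/2}h\|^2\le\|h\|\|h/V\|$. The $L^4$ bounds follow from
$\|w\|_{L^4}^2\ls\|w\|\|w\|_{H^1(B)}$.

If $w=w_0(r)e^{il\theta}\in H^1(B)$ with $l\ne0$, then
\[
\|w\|_{L^\infty}^2\le2\int_0^1|w_0||w_0'|\,dr\ls|l|^{-1}\|\nabla_\perp w\|^2 .
\]
For $|n|\ge2$, the angular frequencies that occur in $h$, and in $\nabla_\perp h$
for scalar $h$, satisfy $|l|\ge N/3$. This gives the two bounds involving $N$.
For $|n|\le1$, use Agmon's inequality
$\|h\|_{L^\infty}^2\ls\|h\|\|h\|_{H^2(B)}$.

The function $|\nabla h|$ is radial. So the one-dimensional Agmon inequality gives
$\|\nabla h\|_{L^\infty(r>1/2)}^2\ls\|\nabla h\|\|\nabla h\|_{H^1(B)}\ls\La^{-1}$.
This also bounds $h/V$ on $r>1/2$. On $r<1/2$ we use the bound for
$\|h\|_{L^\infty}$.

For \eqref{prod}, estimate $g/V$ in $L^\infty$ in the terms $gh/V$ and
$V^{-1/2}g\nabla h$. The remaining term $V^{-1/2}h\nabla g$ is bounded by
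$\|V^{-1/2}h\|\|\nabla g\|_{L^\infty(r>1/2)}$ on $r>1/2$, and by
$C\|h\|_{L^4}\|\nabla g\|_{L^4}$ on $r<1/2$.
\end{proof}

\end{document}
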